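\documentclass[11pt]{amsart}
\usepackage{amssymb,booktabs,enumitem,fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\LP}{\operatorname{LP}}
\newcommand{\exc}{\operatorname{exc}}
\newcommand{\tp}{\operatorname{top}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\ALG}{\textsc{Lookahead}}
\newcommand{\W}{\mathcal W}
\newcommand{\K}{\mathcal K}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{An $11/8$-approximation for graphic TSP by elimination trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a graphic TSP tour of length at most $\frac{11}{8}=1.375$ times the
value of the subtour relaxation can be found in polynomial time. The best previous
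bounds are due to Gupta, Sohrabi and Tun\c{c}el, who prove
$\frac{89}{64}\approx1.3906$ and report a Lean-verified bound of about $1.38575$.
Our algorithm builds a removable pairing from an elimination tree, which need not be
a depth-first search tree, and it chooses this tree by looking ahead along paths.
The analysis works with the dual of a totally unimodular covering problem. It shows
that the tour exceeds $\frac43$ times the subtour value by at most $\frac1{24}$ of
the cyclomatic number of the support. We also obtain the ratio $\frac{11}{8}+\eps$
for the path version. The conjectured bound $\frac43$ remains open.
\end{abstract}

\maketitle

\section{Introduction}

Gupta, Sohrabi and Tun\c{c}el~\cite{GST} recently lowered the approximation ratio
of the graphic Traveling Salesperson Problem (graphic TSP) from $7/5$ to $89/64$.
We lower it to $11/8$. An instance is a connected simple graph $G=(V,E)$ with
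$n\ge2$ vertices and $m$ edges. A \emph{tour} is a connected spanning Eulerian
multigraph made of copies of edges of $G$, and its length is its number of edges.
We compare tours with the subtour relaxation~\cite{DFJ,HK}
\begin{equation}\label{eq:lp}
 \LP(G):=\min\bigl\{x(E):x\in\mathbb R_+^E,\ x(\delta(Y))\ge2
 \text{ for all }\varnothing\ne Y\subsetneq V\bigr\}.
\end{equation}
As usual, $\delta(Y)$ is the cut defined by $Y$, and $x(F)=\sum_{e\in F}x_e$ is
the \emph{weight} of an edge set $F$. The singleton cuts give $\LP(G)\ge n$.

For general metrics, the ratio $3/2$ of Christofides~\cite{Chr} and
Serdyukov~\cite{Ser} also holds against the relaxation~\cite{Wol}, and only a very
small improvement is known~\cite{KKO}. The integrality gap is conjectured to be
$4/3$~\cite{Goe}, and graphic instances show that it is at least this large.

Oveis Gharan, Saberi and Singh~\cite{GSS} were the first to go below $3/2$ for all
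graphic instances. M\"omke and Svensson~\cite{MS} introduced removable pairings and
reached $1.461$. Mucha~\cite{Mucha} showed that their method gives $13/9$, and
Seb\H{o} and Vygen~\cite{SV} combined removable pairings with ear decompositions to
reach $7/5$. The algorithm of Gupta, Sohrabi and Tun\c{c}el~\cite{GST} extends the
pairs to removable stars and optimizes the parity correction. Besides proving the
ratio $89/64$, they report a refinement, verified in Lean, with ratio
$14524/10481\approx1.38575$. Better ratios are known under degree restrictions; see
\cite{MS,WYY} for subcubic graphs and \cite{Newman,GST} for subquartic graphs.

We keep the stars of~\cite{GST} and return to the uniform parity correction
of~\cite{MS}. The gain comes from two other changes. First, the stars are defined by
an elimination tree, which gives the algorithm more choices than a depth-first search
(DFS) does. Second, the analyses in~\cite{MS,Mucha,Newman,GST} construct a cheap
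fractional solution from an optimal solution of~\eqref{eq:lp}, whereas we bound the
value of an integral \emph{dual} solution. Our main result is the following.

\begin{theorem}[General graphs]\label{thm:main}
There is a polynomial-time algorithm that, given a connected simple graph $G$ on
$n\ge2$ vertices, returns a tour of length at most
\[
 \frac43\LP(G)+\frac n{24}-\frac34\ \le\ \frac{11}{8}\LP(G)-\frac34 .
\]
In particular, the integrality gap of~\eqref{eq:lp} is at most $11/8$.
\end{theorem}

In the path version, one seeks a shortest walk between two given vertices that
visits every vertex. Traub, Vygen and Zenklusen~\cite{TVZ} proved that a
polynomial-time $\alpha$-approximation for graphic TSP gives one with ratio
$\alpha+\eps$ for the path version, for every fixed $\eps>0$.

\begin{corollary}
For every fixed $\eps>0$, the path version of graphic TSP has a polynomial-time
$(11/8+\eps)$-approximation algorithm.
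\end{corollary}

Table~\ref{tab:results} compares Theorem~\ref{thm:main} with the earlier bounds.

\begin{table}[ht]
\small
\caption{Ratios for graphic TSP, relative to $\LP(G)$.}\label{tab:results}
\begin{tabular}{lll}
\toprule
Source & Ratio & Distance to $4/3$\\
\midrule
Seb\H{o} and Vygen~\cite{SV} & $7/5=1.4$ & $0.0667$\\
Gupta, Sohrabi and Tun\c{c}el~\cite{GST} & $89/64=1.390625$ & $0.0573$\\
Lean-verified refinement~\cite{GST} & $14524/10481\approx1.38575$ & $0.0524$\\
Theorem~\ref{thm:main} & $11/8=1.375$ & $0.0417$\\
\bottomrule
\end{tabular}
\end{table}

\section{An Overview of the Techniques}

\subsection{Elimination trees}
An elimination tree records a process that deletes a vertex and then recurses on
each component that remains. The edges from a deleted vertex to one such component
form a star. We select edges from the stars so as to obtain a $2$-vertex-connected
subgraph. Two edges of each star are free. Each further edge adds $2/3$ to the tour
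bound $4n/3-2/3$, and the least possible number of further edges is the
\emph{excess} of the tree.

In the DFS construction of~\cite{MS}, one free edge of each star is spent on reaching
the next vertex. This is unnecessary when the next vertex is a cut vertex of its
component. We therefore delete a cut vertex whenever possible.

\subsection{The dual of the covering problem}
The excess is the value of a totally unimodular linear program. Its dual describes
an obstruction of Hall type. The obstruction consists of some overloaded stars and
some subtrees, called \emph{pieces}, whose edges to higher levels all lie in these
stars. By the cut-vertex rule, the last star that meets a piece keeps both of its
free edges. The subtour constraints also restrict the shape of a piece that has few
edges.

\subsection{Looking ahead}
When a component has no cut vertex, the algorithm compares several paths along which
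it could continue. It prefers paths that start with a heavy edge and that break many
cycles. The algorithm does not know the pieces, but each piece offers it a good path.
Hence the path it selects is at least as good. This lets us charge each unit of
excess to sixteen independent cycles of $G$, apart from a term that accounts for
vertices of fractional degree above two.

\begin{theorem}[Bound by the cyclomatic number]\label{thm:cyclo}
Let $G$ be simple and $2$-vertex-connected, and let $x\in[0,1]^E$ be a rational
feasible solution of~\eqref{eq:lp}. The algorithm \ALG{} runs in polynomial time and
returns a tour of length at most
\[
 \frac43x(E)+\frac{m-n+1}{24}-\frac23 .
\]
\end{theorem}

An extreme point of~\eqref{eq:lp} has at most $2n-3$ nonzero
coordinates~\cite{CFN}. Theorem~\ref{thm:main} follows from this fact and
Theorem~\ref{thm:cyclo} by standard reductions.

\subsection{Outline}
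Section~\ref{sec:trees} obtains tours from elimination trees, and
Section~\ref{sec:cover} studies the covering problem and its dual.
Section~\ref{sec:alg} describes \ALG{}. Section~\ref{sec:analysis} derives
Theorem~\ref{thm:cyclo} from two local estimates, which are proved in
Appendices~\ref{app:piece} and~\ref{app:vertex}. Appendix~\ref{app:reduction}
deduces Theorem~\ref{thm:main}.

\section{Removable stars from an elimination tree}\label{sec:trees}

Except in Appendix~\ref{app:reduction}, $G$ is simple and $2$-vertex-connected, so
$n\ge3$. We write $(a)_+=\max\{a,0\}$.

Fix a root $r$. We define vertex sets called \emph{branches}, each with a
\emph{center} outside it. The first branch is $V\setminus\{r\}$, and its center is
$r$. In each branch $B$ we choose a vertex $\tp(B)$. The vertex sets of the
components of $G[B]-\tp(B)$ are again branches, with center $\tp(B)$. We write $c(B)$
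for the center of $B$. Making $c(B)$ the parent of $\tp(B)$ gives a rooted tree $T$
on $V$, called an \emph{elimination tree}; see~\cite{Liu}. The edges of $T$ need not
be edges of $G$.

The $n-1$ branches are the vertex sets of the subtrees rooted at nonroot vertices.
Every neighbor of a branch $B$ outside $B$ is $c(B)$ or an ancestor of $c(B)$. Thus
every edge of $G$ joins a vertex, its \emph{lower end}, to a proper ancestor, its
\emph{upper end}. Likewise, every connected subgraph has a \emph{highest} vertex,
which is an ancestor of all its other vertices. Define
\[
\begin{aligned}
 S(B)&:=\{\text{edges between $c(B)$ and $B$}\},& t(B)&:=|S(B)|-1,\\
 C(B)&:=\delta(B)\setminus S(B),&
 U(v)&:=\{\text{edges with lower end $v$}\}.
\end{aligned}
\]
We call $S(B)$ the \emph{star} of $B$. For a DFS tree, the stars with at least two
edges are those of~\cite{GST}. The stars are nonempty and partition $E$, so
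\begin{equation}\label{eq:tsum}
 \sum_B t(B)=m-n+1 .
\end{equation}

A nonroot vertex is \emph{unary} if it has exactly one child. We call $T$
\emph{proper} if every unary vertex is adjacent in $G$ to its parent. The
\emph{demands} of $T$ are the sets $C(B)$ for the branches $B\ne V\setminus\{r\}$,
and the sets $U(v)$ for the unary vertices $v$. Demands with different indices are
regarded as different. If $T$ is proper, every demand is nonempty; for $C(B)$ this
holds because $c(B)$ is not a cut vertex of $G$.

A \emph{removable pairing} of a graph consists of an edge set $R$ and disjoint pairs
of edges of $R$, subject to two conditions. The two edges of a pair share a vertex of
degree at least three. Deleting any subset of $R$ with at most one edge from each
pair leaves the graph connected.

\begin{theorem}[M\"omke and Svensson {\cite[Theorem~3.2]{MS}}]\label{thm:MS}
Given a $2$-vertex-connected graph $(V,F)$ and a removable pairing with edge set $R$,
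one can find in polynomial time a tour of length at most $\frac43|F|-\frac23|R|$.
\end{theorem}

\begin{lemma}\label{lem:tour}
If $F\subseteq E$ meets every star and every demand, then one can find in polynomial
time a tour of length at most
\[
 \frac43n-\frac23+\frac23\sum_B\bigl(|F\cap S(B)|-2\bigr)_+ .
\]
\end{lemma}

\begin{proof}
By induction from the leaves, an edge set that meets every star induces a connected
graph on every branch and on $V$. In particular, $(V,F)-r$ is connected.

Let $u\ne r$, and let $a\ne r$ be a proper ancestor of $u$. If $a$ is unary, an edge
of $F\cap U(a)$ joins $a$ to a higher vertex. Otherwise $a$ is the center of a branch
$B$ that avoids $u$, and $F$ joins $B$ both to $a$ and, through $C(B)$, to a higher
vertex. Hence all proper ancestors of $u$ are connected to $r$ in $(V,F)-u$. Every
other vertex of $V\setminus\{u\}$ lies in a branch $B$ that avoids $u$ and whose
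center is $u$ or a proper ancestor of $u$. An edge of $F\cap C(B)$ or $F\cap S(B)$,
respectively, joins $B$ to a proper ancestor of $u$. Thus $(V,F)$ is
$2$-vertex-connected.

Let $k_B=|F\cap S(B)|$. If $c(B)\ne r$ and $k_B\ge2$, put these $k_B$ edges in $R$
and pair two of them. The vertex $c(B)$ has a third edge in $F$, which lies in
$U(c(B))$ or in another star. For the star at $r$ we have $k_B\ge2$, and we put all
but one of its edges in $R$, unpaired. Every permitted deletion leaves an edge of each
star, so this is a removable pairing. Each star contributes
$\frac43+\frac23(k_B-2)_+$ to $\frac43|F|-\frac23|R|$, and the star at $r$
contributes an additional $\frac23$. Now apply Theorem~\ref{thm:MS}.
\end{proof}

\section{The covering LP}\label{sec:cover}

Let $T$ be proper. Its \emph{excess} $\exc(T)$ is the value of the linear program
\begin{equation}\label{eq:cover}
\begin{aligned}
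 \text{minimize}\quad&\textstyle\sum_B z_B\\
 \text{subject to}\quad&\xi(D)\ge1&&\text{for every demand $D$},\\
 &\xi(S(B))-z_B\le2&&\text{for every branch $B$},\\
 &\xi\in\mathbb R^E_+,\quad z\ge0.
\end{aligned}
\end{equation}
This program plays the role of the circulation problem of~\cite{MS}.

\begin{definition}
An \emph{obstruction} $(\W,I,\K)$ consists of a set $\W$ of branches, a set $I$ of
unary vertices, and a set $\K$ of branches other than $V\setminus\{r\}$. The
\emph{chosen demands} $U(v)$, $v\in I$, and $C(K)$, $K\in\K$, must be pairwise
disjoint and contained in $\bigcup_{B\in\W}S(B)$. The \emph{value} of the obstruction
is $|I|+|\K|-2|\W|$. We call the members of $\W$ and their stars \emph{priced}, and
the members of $\K$ \emph{pieces}.
\end{definition}

\begin{theorem}\label{thm:minmax}
The excess of $T$ equals the maximum value of an obstruction. A tour of length at most
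$\frac43n-\frac23+\frac23\exc(T)$ can be found in polynomial time.
\end{theorem}

\begin{proof}
Direct $T$ away from $r$. For each $v\ne r$, add new vertices $v',v''$ and arcs $v'v$
and $vv''$. This gives a directed tree. For $v=\tp(B)$, label the arc $v'v$ by
$S(B)$, the arc from $c(B)$ to $v$ by $C(B)$, and the arc $vv''$ by $U(v)$. Let
$e\in S(B)$ have lower end $y$. The labels that contain $e$ are exactly those on the
directed path from $\tp(B)'$ to $y''$. So the incidence matrix of stars and demands
against edges is a submatrix of a network matrix, and it is totally
unimodular~\cite[Section~19.3]{Sch}. Hence~\eqref{eq:cover} and its dual have
integral optimal solutions.

Take the support of an integral optimal $\xi$, and add one edge from each star that it
misses. Lemma~\ref{lem:tour} then gives the tour. The dual maximizes
$\sum_D\alpha_D-2\sum_B\pi_B$ over $\alpha,\pi\ge0$ subject to
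$\sum_{D\ni e}\alpha_D\le\pi_B\le1$ for all $B$ and all $e\in S(B)$. Since demands are
nonempty, its integral solutions are exactly the obstructions.
\end{proof}

Among the obstructions of maximum value, take one that minimizes $|\W|$ and, subject
to this, $\sum_{K\in\K}|K|$. We call it a \emph{minimal obstruction}.

\begin{lemma}\label{lem:minimal}
A minimal obstruction has the following properties.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item Every priced star meets at least three chosen demands. In particular, it has at
least three edges.
\item If $K$ is a piece and $K'\subsetneq K$ is a branch, then
$C(K')\not\subseteq C(K)$. If $K'$ is also a piece, then some priced branch $B$
satisfies $K'\subsetneq B\subseteq K$.
\item Let $K$ be a piece with center $c$, and let $B$ be the smallest branch whose star
meets $C(K)$. Then $B\supsetneq K\cup\{c\}$, and $c$ is a cut vertex of $G[B]$.
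\end{enumerate}
\end{lemma}

\begin{proof}
(a) Otherwise remove the branch from $\W$ and drop the chosen demands that its star
meets. The value does not decrease.

(b) Suppose that $K'$ is a piece. Then $C(K')$ is nonempty and disjoint from $C(K)$.
An edge of $C(K')$ therefore has its upper end in $K\cup\{c(K)\}$, and its star belongs
to the required branch $B$. If $K'$ is not a piece and $C(K')\subseteq C(K)$, we can
replace $K$ by $K'$, contrary to minimality.

(c) The branches whose stars meet $C(K)$ all contain $K\cup\{c\}$, so they are nested.
By the choice of $B$, the only neighbor of $K$ in $B\setminus K$ is $c$. If
$B=K\cup\{c\}$, then $S(B)$ meets no chosen demand other than $C(K)$ and $U(c)$,
contrary to~(a). Hence $c$ separates $K$ from the rest of $B$.
\end{proof}

\section{Graphic TSP using the \ALG{} Algorithm}\label{sec:alg}

Fix a feasible solution $x\in[0,1]^E$ of~\eqref{eq:lp}. The algorithm builds an
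elimination tree from an arbitrary root downward. When it chooses $\tp(B)$, it also
assigns a \emph{rate} $\rho(B)\in[\frac12,8]$ to $B$. For $e\in S(B)$ we write
$\rho_e=\rho(B)$. In the analysis, the rate will be the amount per unit of weight
that a priced star charges to the pieces.

\begin{definition}\label{def:opening}
Let $B$ be a branch with center $u$ such that $G[B]$ is $2$-vertex-connected. Let
$P=(v_1,\dots,v_s)$ be a path in $G[B]$ with $s\ge1$ and $uv_1\in E$. Put
$B_i=B\setminus\{v_1,\dots,v_i\}$. Let $d_i$ be the number of neighbors of $v_i$ in
$B_i$, and let $\omega_i$ be the weight of the edges from $v_i$ to vertices outside
$B_i$. We call $P$ an \emph{opening} of $B$ if
\begin{enumerate}[label=(O\arabic*),leftmargin=*]
\item $G[B_i]$ is nonempty and connected for every $i\le s$;
\item $d_i\le2$ for every $i<s$, with equality for at most two such $i$;
\item $\omega_1\ge\frac18$.
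\end{enumerate}
With $e$ ranging over the edges between $v_1$ and $V\setminus(B\cup\{u\})$, define
\[
 k(P):=\sum_{i<s}(d_i-1)+\min\{2,\,d_s-1,\,8\omega_s\},
 \qquad
 A(P):=\sum_e\bigl(1+(16-\rho_e)x_e\bigr),
\]
and
\[
 \val(P):=\frac{16(1-x_{uv_1})-k(P)-A(P)}{2-x_{uv_1}} .
\]
\end{definition}

The edges in $A(P)$ lie in stars of larger branches, so their rates are already known.
Since $k(P),A(P)\ge0$, we have $\val(P)\le8$.

\medskip
\noindent\textbf{Algorithm \ALG{}.}
For each branch $B$, apply the first rule that is applicable.
\begin{enumerate}[label=(R\arabic*),leftmargin=*]
\item If an opening $(v_1,\dots,v_s)$ was selected for a branch $B'$, and $B=B'_i$
with $1\le i<s$, let $\tp(B)=v_{i+1}$.
\item If $G[B]$ has a cut vertex, let $\tp(B)$ be one.
\item If $|S(B)|\le2$, let $\tp(B)$ be the lower end of a heaviest edge of $S(B)$.
\item Otherwise $G[B]$ is $2$-vertex-connected. If $B$ has an opening, select one, $P$,
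of minimum value. Let $\tp(B)$ be its first vertex, and put
$\rho(B)=\max\{\frac12,\val(P)\}$. If $B$ has no opening, let $\tp(B)$ be any neighbor
of $c(B)$ in $B$, and put $\rho(B)=8$.
\end{enumerate}
Under (R1)--(R3), put $\rho(B)=\frac12$. Return the tour that
Theorem~\ref{thm:minmax} gives for the resulting tree $T$.
\medskip

Rule (R2) produces a vertex with at least two children, and each of the other rules
chooses a neighbor of $c(B)$. So $T$ is proper. If $(v_1,\dots,v_s)$ is the opening
selected for $B$, then each $v_i$ is unary and each $B_i$ is a branch, with
\[
 c(B_i)=v_i,\qquad |S(B_i)|=d_i,\qquad x(U(v_i))=\omega_i .
\]
We call $B_1,\dots,B_s$ the branches \emph{of the opening}. Different selected
openings have no branch in common.

By (O2), at most $4n$ openings of a branch start at a given vertex. If $\Delta$ is a
common denominator of $x$, each level of $T$ multiplies a common denominator of the
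rates along a root path by at most $2\Delta$. Hence the algorithm runs in polynomial
time.

\section{Bounding the excess}\label{sec:analysis}

Let $T$ be the tree built by \ALG{}, and fix a minimal obstruction $(\W,I,\K)$. Put
$\eta_v=x(\delta(v))-2\ge0$, so that $\sum_v\eta_v=2(x(E)-n)$. We will prove that
\begin{equation}\label{eq:goal}
 16\exc(T)\le m-n+1+16\sum_{v\in V}\eta_v .
\end{equation}

\subsection{The structure of the obstruction}
Let $\W_1=\{B:\tp(B)\in I\}$ and $\W_0=\W\setminus\W_1$.

\begin{lemma}\label{lem:structure}
\leavevmode
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item Every $B\in\W_1$ is priced and was handled by \textup{(R4)}.
\item For every piece $K$, some branch $B^*\in\W_0$ has a star that meets $C(K)$ and is
contained in $G[B]$ for every $B\in\W_1$ whose star meets $C(K)$.
\item Let $B_1,\dots,B_s$ be the branches of the opening selected for some $B\in\W_1$.
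None of them is a piece. Hence a piece that contains one of them contains $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The vertex $v=\tp(B)$ is unary. The edge from $v$ to $c(B)$ lies in both $U(v)$ and
$S(B)$, so $B$ is priced and $|S(B)|\ge3$. This excludes (R1) and (R3). Rule (R2) is
excluded because $v$ is unary.

(b) Let $B^*$ be the smallest branch whose star meets $C(K)$. It is priced. By
Lemma~\ref{lem:minimal}(c), $G[B^*]$ has a cut vertex, so $B^*\in\W_0$ by~(a). Every
other branch whose star meets $C(K)$ contains $B^*\cup\{c(B^*)\}$.

(c) Let $j$ be least such that $B_j$ is a piece. The edges of $S(B)$ that end in $B_j$
lie in $C(B_j)$, and so in no other chosen demand. An edge of $S(B)$ that ends at
$v_i$, with $i\le j$, lies in no demand other than $U(v_i)$ and
$C(B_1),\dots,C(B_{i-1})$. For $i\ge2$ we have $v_i\notin I$, because $U(v_i)$ meets
$S(B_{i-1})$, which has at most two edges and is therefore unpriced. Thus $S(B)$ meets
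at most two chosen demands, contrary to Lemma~\ref{lem:minimal}(a).
\end{proof}

\subsection{Prices and bonuses}
Call a branch of $\W_0$ \emph{special} if it is the branch $B_1$ of the opening
selected for some $B\in\W_1$. This opening has $s=1$, because $d_1\ge3$. For priced
$B$, define
\[
 \hat\rho(B):=
 \begin{cases}
  \rho(B),&B\in\W_1,\\
  0,&B\text{ is special},\\
  \frac12,&\text{otherwise},
 \end{cases}
 \qquad\qquad p(B):=16-\hat\rho(B).
\]
Thus $\hat\rho(B)\le\rho(B)$ and $8\le p(B)\le16$. We write $\hat\rho_e$ and $p_e$ for
these values when $e\in S(B)$. For every branch $B$, let
\[
 o(B):=x\bigl(\delta(c(B))\setminus S(B)\bigr).
\]

A branch $B$ is \emph{exposed} in a piece $K$ if $B\subseteq K$ and no priced branch
$B'$ satisfies $B\subseteq B'\subseteq K$. Let $\mu(K)$ be the sum of $t(B)$ over the
branches exposed in $K$. We give a \emph{bonus} $b(B)$ to some priced branches.
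\begin{enumerate}[label=(B\arabic*),leftmargin=*]
\item Suppose that the last branch $B_s$ of the opening selected for a member of $\W_1$
is priced. Its bonus is $\min\{2,d_s-1,8\omega_s\}$, increased by one if $B_s$ is
special.
\item A priced piece $K$ has bonus $8\bigl(2-x(S(K))\bigr)_+$.
\item If an unpriced piece $K$ contains a priced branch, fix an inclusion-maximal
priced branch $B\subseteq K$. Its bonus is $\min\{1,8o(B)\}$.
\end{enumerate}
All other bonuses are zero. For a piece $K$, let $\beta(K)$ be the bonus given on its
account in (B2) or (B3), and let $\beta(K)=0$ if neither applies.

\begin{lemma}\label{lem:disjoint}
A branch is exposed in at most one piece, and an exposed branch is not a branch of an
opening selected for a member of $\W_1$. No branch receives two bonuses, and a piece can
receive one only by \textup{(B2)}. A priced branch $B$ that is not a piece satisfies
\[
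 b(B)\le p(B)\min\{1,o(B)\}.
\]
\end{lemma}

\begin{proof}
Suppose that $B$ is exposed in $K$, or is a maximal priced branch contained in $K$.
Then no priced $B'$ satisfies $B\subsetneq B'\subseteq K$. By
Lemma~\ref{lem:minimal}(b), $K$ is the smallest piece containing $B$. So $B$ determines
$K$, and $B$ is not a piece unless $B=K$. By Lemma~\ref{lem:structure}(c), $B$ is not a
branch of an opening selected for a member of $\W_1$, and the branches in (B1) are not
pieces. This proves the first two sentences.

In (B1) we have $\omega_s=o(B_s)$. Thus $b(B)\le8\min\{1,o(B)\}$ unless $B$ is special.
If $B$ is special, then $p(B)=16$, and $o(B)\ge\frac18$ by (O3). Hence
$b(B)\le\min\{3,8o(B)+1\}\le16\min\{1,o(B)\}$.
\end{proof}

\subsection{The contribution of each piece and each vertex}
For a piece $K$, put $X=x(C(K))$ and $\sigma=x(\delta(K))-2\ge0$, and define
\[
 \eps(K):=\max\Bigl\{X-1,\ \tfrac12\min\{\sigma,X\}\Bigr\},
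 \qquad
 \tau(K):=1+\eps(K)-X .
\]
Both numbers are nonnegative. The next lemma is the main estimate.

\begin{lemma}[Proved in Appendix~\ref{app:piece}]\label{lem:piece}
Every piece $K$ satisfies
\[
 \sum_{e\in C(K)}\hat\rho_ex_e\le|C(K)|+\mu(K)+\beta(K)+16\eps(K).
\]
\end{lemma}

The remaining terms are charged to the centers. For a branch $B$, let
\[
 q(B):=\mathbf 1_{\{B\in\W\}}\Bigl(p(B)\bigl(x(S(B))-2\bigr)+b(B)\Bigr)
       +\mathbf 1_{\{B\in\K\}}\,16\tau(B).
\]

\begin{lemma}[Proved in Appendix~\ref{app:vertex}]\label{lem:vertex}
Every vertex $u$ satisfies $\sum_{B:\,c(B)=u}q(B)\le16\eta_u$.
\end{lemma}

\subsection{The resulting tour bound}

\begin{proof}[Proof of Theorem~\ref{thm:cyclo}]
By Theorem~\ref{thm:minmax}, $16\exc(T)=16|I|+16|\K|-32|\W|$. Every priced $B$
satisfies
\[
 -32=p(B)\bigl(x(S(B))-2\bigr)-2\hat\rho(B)-\sum_{e\in S(B)}p_ex_e .
\]
The chosen demands are disjoint and lie in priced stars. Therefore
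\begin{equation}\label{eq:split}
\begin{aligned}
 16\exc(T)\le{}&
 \sum_{B\in\W_1}\Bigl(16-2\rho(B)-\sum_{e\in U(\tp(B))}p_ex_e\Bigr)
 +\sum_{K\in\K}\Bigl(16-\sum_{e\in C(K)}p_ex_e\Bigr)\\
 &-|\W_0|+N+\sum_{B\in\W}p(B)\bigl(x(S(B))-2\bigr),
\end{aligned}
\end{equation}
where $N$ is the number of special branches.

Let $B\in\W_1$, $u=c(B)$ and $v=\tp(B)$. Suppose that an opening $P$ was selected for
$B$, and put $k_B=k(P)$. The inequality $\rho(B)\ge\val(P)$ says that
\[
 16-2\rho(B)-(16-\rho(B))x_{uv}\le k_B+A(P).
\]
Since $p_e\ge16-\rho_e$ for all $e\in U(v)$, the term of $B$ in the first sum
of~\eqref{eq:split} is at most $|U(v)|-1+k_B$. If $B$ has no opening, then $\rho(B)=8$,
and the same bound holds with $k_B=0$.

For a piece $K$, we have $16-16X=16\tau(K)-16\eps(K)$. By Lemma~\ref{lem:piece}, its
term in the second sum is at most $|C(K)|+\mu(K)+\beta(K)+16\tau(K)$.

We now collect these bounds. Since $|I|=|\W_1|$ and the chosen demands are disjoint,
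\[
 \sum_{v\in I}\bigl(|U(v)|-1\bigr)+\sum_{K\in\K}|C(K)|-|\W_0|\le\sum_{B\in\W}t(B).
\]
In an opening, the branches $B_i$ with $i<s$ are unpriced and have $t(B_i)=d_i-1$. The
last term of $k(P)$ is at most $t(B_s)$, and it is included in $b(B_s)$ if $B_s$ is
priced. Exposed branches are unpriced. So Lemma~\ref{lem:disjoint} gives
\[
 \sum_{B\in\W_1}k_B+N+\sum_{K\in\K}\bigl(\mu(K)+\beta(K)\bigr)
 \le\sum_{B\notin\W}t(B)+\sum_{B\in\W}b(B).
\]
Substituting into~\eqref{eq:split} yields $16\exc(T)\le\sum_Bt(B)+\sum_Bq(B)$. By
\eqref{eq:tsum} and Lemma~\ref{lem:vertex}, this proves~\eqref{eq:goal}. The tour of
Theorem~\ref{thm:minmax} therefore has length at most
\[
 \frac43n-\frac23+\frac23\Bigl(\frac{m-n+1}{16}+2\bigl(x(E)-n\bigr)\Bigr)
 =\frac43x(E)+\frac{m-n+1}{24}-\frac23 .\qedhere
\]
\end{proof}

\section{Discussion}

We have not proved the $4/3$ conjecture for graphic instances. By
Theorem~\ref{thm:minmax}, it would follow if every $2$-vertex-connected graph had a
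proper elimination tree with
\[
 \exc(T)\le2\bigl(\LP(G)-n\bigr).
\]
Inequality~\eqref{eq:goal} proves this up to the additive term $(m-n+1)/16$. We can
neither prove nor refute the statement without that term.

The constant $16$ comes from the local estimates in Appendix~\ref{app:piece}. One of
them is tight for a piece that forms a cycle with its center and receives two edges of
weight $\frac12$. We know no graph on which \ALG{} attains the ratio $11/8$. We also do
not know whether the optimized parity correction of~\cite{GST} gives a better guarantee
when it is applied to our trees.

\appendix

\section{The contribution of a piece}\label{app:piece}

This appendix proves Lemma~\ref{lem:piece}.

\subsection{Scalar inequalities}
For $0\le a\le1$, define
\[
 \varphi(a,\kappa):=\frac{a\,(16(1-a)-\kappa)}{2-a}.
\]
This function is nonincreasing in $\kappa$.

\begin{lemma}\label{lem:scalar}
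Let $0\le a\le1$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item If $(15-\kappa+\lambda)^2\le124\lambda$, then
$\varphi(a,\kappa)\le\lambda+\frac a2$. This applies to
$(\kappa,\lambda)=(1,\frac{21}{10})$, $(2,\frac95)$, $(3,\frac32)$ and $(5,1)$.
\item $\varphi(a,1)\le1+3a$.
\item $\varphi(a,1)\le\frac32+\frac a2$ if $a\le\frac14$ or $a\ge\frac34$.
\item $\varphi(a,2)\le2$.
\item $\varphi(a,\min\{2,8a\})\le\frac12+\frac92a-2a^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Subtract the left side from the right side and multiply by $2-a$. In (i)--(iv) we obtain,
respectively,
\[
 \tfrac{31}2a^2-(15-\kappa+\lambda)a+2\lambda,\qquad
 13a^2-10a+2,\qquad
 3-\tfrac{31}2a(1-a),\qquad
 4(2a-1)^2 .
\]
The first two have nonpositive discriminant. The third is positive because
$a(1-a)\le\frac3{16}$. In (v) we obtain
\[
 1-\tfrac{15}2a+\tfrac{15}2a^2+2a^3+a\min\{2,8a\}.
\]
This is at least $1-\frac{15}2a+\frac{31}2a^2$ if $a\le\frac14$, and at least
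$1-\frac{11}2a+8a^2$ if $a\ge\frac14$. Both quadratics have negative discriminant.
\end{proof}

\subsection{The edges entering a piece}
Fix a piece $K$ with center $c$, and omit $K$ from the notation $\eps,\mu,\beta$. Let
$E_1$ be the set of edges of $C(K)$ that lie in stars of members of $\W_1$. Put
$\ell=|C(K)\setminus E_1|$. By Lemma~\ref{lem:structure}(b), $\ell\ge1$. For $e\in E_1$,
let $B^e\in\W_1$ be the branch whose star contains $e$, and define
\[
 h(e):=\bigl(\rho_e-\tfrac12\bigr)x_e-1,\qquad H:=\sum_{e\in E_1}h(e).
\]
The left side of Lemma~\ref{lem:piece} is at most $H+|E_1|+X/2$, and $X\le1+\eps$. So the
lemma holds whenever
\begin{equation}\label{eq:suffices}
 H\le\ell+\mu+\beta-\tfrac12+\tfrac{31}2\eps .
\end{equation}

Let $e\in E_1$ have lower end $y$. Since $\rho_e\le8$,
\begin{equation}\label{eq:light}
 h(e)\le\tfrac{15}2x_e-1 .
\end{equation}
The branch $B^e$ was handled by (R4). Hence every opening $P$ of $B^e$ that starts at $y$
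and has $k(P)+A(P)\ge\kappa$ gives
\begin{equation}\label{eq:option}
 \rho_ex_e\le\max\{x_e/2,\ \varphi(x_e,\kappa)\}.
\end{equation}
By Lemma~\ref{lem:scalar}(i), it follows that
\begin{equation}\label{eq:table}
 h(e)\le\tfrac{11}{10},\ \tfrac45,\ \tfrac12,\ 0
 \qquad\text{if }\kappa=1,\ 2,\ 3,\ 5,\text{ respectively}.
\end{equation}

If the edges from $y$ to $V\setminus B^e$ have weight at least $\frac18$, then the
one-vertex path $(y)$ is an opening of $B^e$ with $k\ge1$. If in addition $y$ has at least
three neighbors in $B^e$, then $k\ge\min\{2,8x_e\}$. Using this opening for
$x_e\ge\frac18$, and~\eqref{eq:light} for $x_e<\frac18$, we obtain from
Lemma~\ref{lem:scalar}(i)--(iii) that
\begin{equation}\label{eq:general}
 h(e)\le\min\bigl\{\tfrac{11}{10},\tfrac52x_e\bigr\},
 \qquad\text{and}\qquad
 h(e)\le\tfrac12\ \text{ unless }\tfrac14<x_e<\tfrac34 .
\end{equation}

\begin{lemma}\label{lem:repeat}
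If a vertex $y\in K$ is incident to at least two edges of $E_1$, then the values $h(e)$ of
these edges sum to at most $\frac12$.
\end{lemma}

\begin{proof}
The branches $B^e$ of these edges are distinct and nested. Say that $e$ \emph{precedes}
$f$ if $B^e\supsetneq B^f$.

Let $e$ precede $f$. We first show that $h(e)+h(f)\le\frac12$. Put $a=x_e$ and
$g=\rho_ea$. The vertex $y$ has at least two neighbors in $B^f$, and it is adjacent to
$c(B^f)\in B^e$. So it has at least three neighbors in $B^e$. Hence
\[
 g\le\tfrac12+\tfrac92a-2a^2 .
\]
For $a\ge\frac18$ this follows from~\eqref{eq:option} and Lemma~\ref{lem:scalar}(v), and
for $a<\frac18$ it follows from $g\le8a$.

If $(y)$ is not an opening of $B^f$, then $x_e,x_f<\frac18$, and both $h(e)$ and $h(f)$
are negative. Otherwise $e$ contributes $1+16a-g$ to $A$ for this opening, so
$k+A\ge\kappa:=2+16a-g$. Put $\lambda=\frac52+\frac a2-g$. Then
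\[
 \lambda\ge2(1-a)^2,\qquad 15-\kappa+\lambda=\tfrac{31}2(1-a).
\]
Since $(31/2)^2\le248$, Lemma~\ref{lem:scalar}(i) applies. With~\eqref{eq:option} it gives
$h(f)\le\lambda-1=\frac12-h(e)$.

By~\eqref{eq:light}, an edge with $h(e)>0$ has $x_e>\frac2{15}$. It contributes at least
$1+8x_e>2$ to $A$ for each edge that it precedes. By~\eqref{eq:table} with $\kappa=5$, an
edge preceded by two such edges has $h\le0$. So at most two of the values are positive,
and the total is at most the sum of the two largest.
\end{proof}

\subsection{Pieces with enough slack}
By~\eqref{eq:general}, $H\le\frac52X$. If $\eps\ge X/2$, then $H\le5\eps$, and
\eqref{eq:suffices} holds. We may therefore assume $\eps<X/2$. By the definition of
$\eps$, this implies
\begin{equation}\label{eq:sigma}
 \sigma\le2\eps .
\end{equation}
If $K$ is priced, then $X=\sigma+2-x(S(K))\le2\eps+\beta/8$. So $H\le5\eps+\beta$, and
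\eqref{eq:suffices} holds. Finally, $H\le\frac52(1+\eps)$ shows that \eqref{eq:suffices}
holds if $\ell+\mu+\beta+13\eps\ge3$. From now on we assume that $K$ is unpriced and
\begin{equation}\label{eq:small}
 \ell+\mu+\beta+13\eps<3 .
\end{equation}

\subsection{Pieces with one vertex}
Let $K=\{y\}$. If $|E_1|\ne1$, then $H\le\frac12$ by Lemma~\ref{lem:repeat}. If $|E_1|=1$
and $\ell=2$, then $H\le\frac{11}{10}$. In both cases \eqref{eq:suffices} holds.

It remains to treat $C(K)=\{e,f\}$ with $E_1=\{e\}$. By~\eqref{eq:general}, we may assume
$\frac14<x_e<\frac34$. Since $x(\delta(y))\ge2$ and $x_{yc}\le1$, we have $x_f>\frac14$.
Write $f=yz$ and $B=B^e$, and let $S(B^*)$ be the star containing $f$. This star has at
least three edges, and it lies in $G[B]$ by Lemma~\ref{lem:structure}(b).

The neighbors of $y$ in $B$ are $c$ and $z$. A component of $G[B]-y-z$ that avoids $c$
would have $z$ as its only neighbor in $B$, which is impossible because $G[B]$ is
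$2$-vertex-connected. Hence $P=(y,z)$ is an opening of $B$, with $d_1=2$, $d_2\ge2$ and
$\omega_2>\frac14$.

If $z$ has at least four neighbors in $B$, then $k(P)=3$. So $H\le\frac12$
by~\eqref{eq:table}, and \eqref{eq:suffices} holds.

Otherwise the edges of $G[B]$ at $z$ are exactly the three edges of $S(B^*)$. Then $z$ is
unary, so it is adjacent to its parent, and this parent lies outside $B$. Thus $z=\tp(B)$.
Since $B$ has an opening, $B^*$ is special, and $\hat\rho_f=0$. Moreover $k(P)=2$. By
\eqref{eq:option} and Lemma~\ref{lem:scalar}(iv),
\[
 \hat\rho_ex_e+\hat\rho_fx_f\le2=|C(K)|,
\]
which proves Lemma~\ref{lem:piece} directly.

\subsection{Pieces with several vertices}
Let $|K|\ge2$ and $v=\tp(K)$. By Lemma~\ref{lem:minimal}(b), every branch with center $v$
has an edge to $c$. If there is only one such branch, then $v$ is unary and is itself
adjacent to $c$. Hence $|S(K)|\ge2$. Since $K$ is exposed in itself, $\mu\ge1$.
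Now~\eqref{eq:small} gives
\[
 \ell=\mu=1,\qquad\beta<1,\qquad\eps<\tfrac1{13}.
\]
Thus $|S(K)|=2$, and the star of every other branch exposed in $K$ has one edge.

We will use two facts. First, the two edges of a cycle at its highest vertex lie in a
common star. Therefore
\begin{equation}\label{eq:cycle}
 \parbox{.84\textwidth}{for every cycle of $G[K]$, the two edges at its highest vertex lie
 in the star of a branch that is contained in $K$ but not exposed in $K$.}
\end{equation}
Second, let $\varnothing\ne D\subsetneq K$. By~\eqref{eq:sigma}, the edges between $D$ and
$K\setminus D$ have weight
\begin{equation}\label{eq:inner}
 \tfrac12\bigl(x(\delta(D))+x(\delta(K\setminus D))-x(\delta(K))\bigr)
 \ge1-\tfrac\sigma2>\tfrac{12}{13}.
\end{equation}

\medskip\noindent\textbf{Step 1: $K$ contains no priced branch.}
Suppose otherwise. Let $B$ be the branch fixed in (B3), and let $u=c(B)\in K$. We show that
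$o(B)\ge\frac18$, which contradicts $\beta<1$.

Suppose first that $u=v$ and that $v$ is unary. Then $K$ was not handled by (R2). It was
not handled by (R4) either, since $|S(K)|=2$. Assume that it was handled by (R1). Then
$K=B'_j$ and $c=v_j$ for the opening $(v_1,\dots,v_s)$ selected for some branch $B'$, with
$j<s$. The stars centered at $v_1,\dots,v_{j-1}$ have at most two edges, so they are
unpriced and do not meet $C(K)$. If $j\ge2$, then $c$ is a cut vertex of $G[B']$, which is
impossible. If $j=1$, then $B'=K\cup\{c\}$, and $S(B')$ meets $C(K)$ because it has at
least three edges. This contradicts Lemma~\ref{lem:minimal}(c). So $K$ was handled by (R3),
and
\[
 o(B)\ge x_{cv}\ge\tfrac12x(S(K))\ge\tfrac12(2-X)\ge\tfrac12(1-\eps)>\tfrac18 .
\]

In every other case, $u$ has a neighbor $u'\in K\setminus B$. We take its parent if $u$ is
unary, and a vertex in another branch with center $u$ if it is not. Let $D$ be the
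component of $G[K]-u$ that contains $u'$. If $D$ meets $B$, then some cycle of $G[K]$
contains $uu'$ and an edge of $S(B)$. These two edges are not in a common star, so the
highest vertex of the cycle is a proper ancestor of $u$. The branch in~\eqref{eq:cycle}
then strictly contains $B$. By the maximality of $B$ it is exposed, a contradiction. Hence
$D\cap B=\varnothing$. All edges between $D$ and $K\setminus D$ therefore lie in
$\delta(u)\setminus S(B)$, and~\eqref{eq:inner} gives $o(B)>\frac{12}{13}$.

\medskip\noindent\textbf{Step 2: $G[K]$ is a path whose ends are the neighbors of $c$ in $K$.}
By Step~1, every branch contained in $K$ is exposed. So $G[K]$ is a tree,
by~\eqref{eq:cycle}. Suppose that a leaf $y$ of this tree is not adjacent to $c$, and let
$y'$ be its neighbor in $K$. If $y$ is an ancestor of $y'$, then $y$ is unary. It is then
adjacent to its parent, which lies in $K\cup\{c\}$ and differs from $y'$. This is
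impossible. Otherwise $\{y\}$ is a branch with center $y'$, and $C(\{y\})\subseteq C(K)$,
contrary to Lemma~\ref{lem:minimal}(b). So every leaf is adjacent to $c$. Since $|S(K)|=2$,
the claim follows.

\medskip\noindent\textbf{Step 3: some edge of $E_1$ ends at an inner vertex of the path.}
Let $\theta$ be the total weight of such edges. Each end of the path has only one edge
inside $K$, so it sends weight at least one out of $K$. Hence
$\theta\le\sigma\le2\eps$. By~\eqref{eq:general} and Lemma~\ref{lem:repeat}, each end
contributes at most $\frac{11}{10}$ to $H$. With~\eqref{eq:light}, we obtain
\[
 H\le\tfrac{11}5+\tfrac{15}2\theta-1\le\tfrac65+15\eps,
\]
and \eqref{eq:suffices} holds.

\medskip\noindent\textbf{Step 4: all edges of $E_1$ end at the ends of the path.}
Let $f=wz$ be the unique edge of $C(K)\setminus E_1$, where $w\in K$. By~\eqref{eq:general}
and Lemma~\ref{lem:repeat}, an end $y$ contributes at most $\frac12$ to $H$ unless it is
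incident to exactly one edge $e\in E_1$ and $x_e>\frac14$. Consider such an end, and put
$B=B^e$. By Lemma~\ref{lem:structure}(b), the star containing $f$ lies in $G[B]$.

If $y=w$, then $y$ has three neighbors in $B$, and the opening $(y)$ has $k=2$.

If $y\ne w$, let $Q=(v_1,\dots,v_s)$ be the path from $y$ to $w$ in $G[K]$. Each vertex of
$Q$ other than $w$ has exactly two neighbors in $B$, and they lie in $Q$ or equal $c$.
Deleting these vertices in order keeps $G[B]$ connected. After $w$ is deleted as well, a
component that avoids $c$ would have $w$ as its only neighbor in $B$. So there is no such
component, and $Q$ is an opening. It has $d_1=2$ and $d_i=1$ for $1<i<s$. It also has
$d_s\ge2$, and $\omega_s>\frac{12}{13}$ by~\eqref{eq:inner}. If $d_s\ge3$, then $k(Q)=3$.

If $d_s=2$, extend $Q$ by $z$. The vertices of $K$ outside $Q$, together with $c$, induce a
connected graph, which contains every neighbor of $Q$ in $B_s\setminus\{z\}$. So a component
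of $G[B_s]-z$ that avoids $c$ would have $z$ as its only neighbor in $B$. Hence the extended
path is an opening. The star containing $f$ has at least three edges, and only $f$ ends in
$K$. Thus $z$ has at least two neighbors in $B_s$. In either case, we have found an opening
that starts at $y\ne w$ and has
\begin{equation}\label{eq:cyclecredit}
 k\ge2+\min\{1,8x_f\}.
\end{equation}

By~\eqref{eq:table}, each end now contributes at most $\frac45$ to $H$. If one of them
contributes at most $\frac12$, then $H\le\frac{13}{10}$, and \eqref{eq:suffices} holds.
Otherwise $E_1=\{e,e'\}$, with one edge at each end, and $h(e),h(e')>\frac12$. Choose $e$ so
that its lower end is not $w$. Then $x_f<\frac18$, by~\eqref{eq:cyclecredit}
and~\eqref{eq:table}. Since $x_e>\frac14$, inequality~\eqref{eq:option} and
Lemma~\ref{lem:scalar}(iv) give
\[
 \rho_ex_e\le\varphi(x_e,2)-8x_f\,\frac{x_e}{2-x_e}\le2-x_f,
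 \qquad
 \rho_{e'}x_{e'}\le2 .
\]
Finally, $\hat\rho_fx_f\le x_f/2$. The left side of Lemma~\ref{lem:piece} is therefore at
most $4=|C(K)|+\mu$. This completes the proof of Lemma~\ref{lem:piece}.\qed

\section{The contribution of a vertex}\label{app:vertex}

The following argument has the same pattern as the estimate at a common center
in~\cite[Appendix~I]{GST}.

\begin{proof}[Proof of Lemma~\ref{lem:vertex}]
Let $B$ have center $u$. Write $a=x(S(B))$ and $o=o(B)$, so that $a+o=2+\eta_u$. We claim
that
\begin{equation}\label{eq:q}
 q(B)>0\quad\Longrightarrow\quad q(B)\le16\min\{\eta_u,\,a-1\}.
\end{equation}
Note that $\min\{\eta_u,a-1\}=a-2+\min\{o,1\}$. If $B$ is not a piece, then~\eqref{eq:q}
follows from Lemma~\ref{lem:disjoint}.

Let $B$ be a piece, and put $X=x(C(B))$. The cuts $\delta(B)$ and $\delta(B\cup\{u\})$ give
$X\ge2-a$ and $X\ge2-o$. If $\tau(B)>0$, then, using $\sigma=a+X-2$,
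\[
 \tau(B)=\min\Bigl\{\frac{a-X}2,\ 1-\frac X2\Bigr\}
 \le\min\Bigl\{a-1,\ \frac{\eta_u}2,\ 1,\ \frac o2\Bigr\}.
\]
By (B2) and $8\le p(B)\le16$, we have $q(B)\le16(a-2)_++16\tau(B)$. If $a\le2$, this
gives~\eqref{eq:q} at once. If $a>2$, it gives $q(B)\le16(a-2+\min\{o,1\})$, which is
again~\eqref{eq:q}.

If at most one branch with center $u$ has $q(B)>0$, the lemma follows from~\eqref{eq:q}. If
there are at least two, their stars are disjoint subsets of $\delta(u)$. Their values
$q(B)\le16(x(S(B))-1)$ then sum to at most $16(x(\delta(u))-2)=16\eta_u$.
\end{proof}

\section{Reduction to sparse \texorpdfstring{$2$}{2}-connected graphs}\label{app:reduction}

The reductions in this appendix are standard; see~\cite{MS,Newman}. We include them to keep
track of the additive constant.

\begin{lemma}\label{lem:box}
If $G$ is $2$-vertex-connected, then~\eqref{eq:lp} has an optimal solution in $[0,1]^E$.
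\end{lemma}

\begin{proof}
Choose an optimal $x$ that minimizes $\sum_e(x_e-1)_+$, and suppose that $x_{uv}>1$. By
optimality, $uv$ lies in a cut of weight two. Suppose that two distinct sets $Y,Y'$ contain
$u$, avoid $v$, and define cuts of weight two. Then
\[
 4=x(\delta(Y))+x(\delta(Y'))
 \ge x(\delta(Y\setminus Y'))+x(\delta(Y'\setminus Y))+2x_{uv}>4,
\]
because at least one of the two differences is nonempty. So exactly one cut of weight two
contains $uv$. This cut contains another edge $f$, and $x_f<1$. Moving a small amount of
weight from $uv$ to $f$ preserves feasibility and contradicts the choice of $x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By induction on $m$, we find a tour of length at most
\begin{equation}\label{eq:induct}
 \frac43\LP(G)+\frac{n-1}{24}-\frac{17}{24}.
\end{equation}
If $G$ is a single edge, then $\LP(G)=2$, and the doubled edge attains~\eqref{eq:induct}.

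Suppose that $G$ has a cut vertex. Take the union of the tours obtained for its blocks
$G_i$, where $G_i$ has $n_i$ vertices. Every cut of a block is also a cut of $G$, so
$\sum_i\LP(G_i)\le\LP(G)$. Since $\sum_i(n_i-1)=n-1$, the bound~\eqref{eq:induct} follows.

Suppose that $G$ is $2$-vertex-connected and $m>2n-3$. Compute an optimal extreme point
of~\eqref{eq:lp}, which is possible in polynomial time~\cite{GLS}. It has at most $2n-3$
nonzero coordinates~\cite{CFN}. Its support is therefore a connected spanning subgraph with
fewer edges and the same value of~\eqref{eq:lp}, and we recurse on it.

Finally, suppose that $G$ is $2$-vertex-connected and $m\le2n-3$. Solve~\eqref{eq:lp} with
the additional constraints $x_e\le1$. By Lemma~\ref{lem:box}, the solution has
$x(E)=\LP(G)$. Theorem~\ref{thm:cyclo} gives a tour of length at most
$\frac43\LP(G)+\frac{n-2}{24}-\frac23$, which equals~\eqref{eq:induct}.

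Each recursive step deletes edges or partitions them among the blocks, so the running time is
polynomial. The expression~\eqref{eq:induct} equals $\frac43\LP(G)+\frac n{24}-\frac34$. Since
$n\le\LP(G)$, it is at most $\frac{11}8\LP(G)-\frac34$.
\end{proof}

\end{document}
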